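# An exponentially better lower bound for the number of irregular primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of irregular primes up to $x$ is at least
$$(1+o(1))\frac{\log x\,\log\log\log x}{(\log\log x)^2}.$$
The best previous bound was $(1+o(1))\log\log x/\log\log\log x$, and the weaker estimate $\gg \log x/(\log\log x)^2$ was known only conditionally. On average over $x$ we obtain the order $\log x/\log\log x$. We also prove that almost every even integer is the index of an irregular pair. The same results hold for the Euler numbers, and we show that the Hurwitz numbers have infinitely many irregular primes.

## 1. Introduction

Throughout, $p$ and $\ell$ denote primes, $\log_2=\log\log$ and $\log_3=\log\log\log$.

The Bernoulli, Euler and Hurwitz numbers are defined by
$$
\frac{t}{e^t-1}=\sum_{k\ge0}B_k\frac{t^k}{k!},\qquad
\frac1{\cosh t}=\sum_{k\ge0}E_k\frac{t^k}{k!},\qquad
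\sum_{0\ne\mu\in\mathbb Z[i]}\mu^{-4n}=\frac{(2\varpi)^{4n}}{(4n)!}H_{4n},
$$
where $\varpi=2\int_0^1(1-t^4)^{-1/2}dt$. All of them are rational.

Let $X$ be one of $B,E,H$. Put $\kappa=2$ if $X$ is $B$ or $E$, and $\kappa=4$ if $X=H$. We call $(p,k)$ an *$X$-irregular pair* if $k$ is a positive multiple of $\kappa$, $k\le p-3$, and $p$ divides the numerator of $X_k$. A prime that occurs in such a pair is *$X$-irregular*. Let $I_X(x)$ be the number of $X$-irregular primes up to $x$. The $B$-irregular primes are Kummer's irregular primes, those that divide the class number of $\mathbb Q(\zeta_p)$.

### Previous results

Jensen [6] proved in 1915 that there are infinitely many irregular primes. Carlitz [1] gave a simple proof and also treated $E$-irregular primes. Siegel [13] conjectured that the irregular primes have density $1-e^{-1/2}$ among the primes.

The best known lower bound is due to Luca, Pizarro-Madariaga and Pomerance [7] (see also [4, 8, 12]). They proved that
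$$
I_B(x),\ I_E(x)\ \ge\ (1+o(1))\frac{\log_2x}{\log_3x}.
$$
Assuming unproved statements in Diophantine approximation, they improved this to
$$
I_B(x),\ I_E(x)\ \gg\ \frac{\log x}{(\log_2x)^2}.\tag{1}
$$

Prime divisors of Hurwitz numbers occur in the elliptic analogues of Kummer's criterion due to Robert [11] and to Coates and Wiles [3]. I know of no earlier proof that $I_H(x)\to\infty$.

### New results

Our first theorem proves (1) unconditionally and improves on it.

**Theorem 1.** *For $X\in\{B,E,H\}$, as $x\to\infty$,*
$$
I_X(x)\ \ge\ \Big(\frac2\kappa+o(1)\Big)\frac{\log x\,\log_3x}{(\log_2x)^2}.
$$
*In particular, there are infinitely many $H$-irregular primes.*

On average we can do better.

**Theorem 2.** *There is $c>0$ such that, for $X\in\{B,E,H\}$ and all large $x$,*
$$
\int_2^x\frac{I_X(t)}{t\log t}\,dt\ \ge\ c\,\frac{\log x}{\log_2x}.
$$
*Consequently*
$$
\limsup_{x\to\infty}\frac{I_X(x)}{\log x/\log_2x}\ge c
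\qquad\text{and}\qquad
\sum_{p\ X\text{-irregular}}\frac1{\log p}=\infty .
$$

For comparison, about $\log x/(2\log_2x)$ of the numbers $B_{2n}$ have numerator at most $x$ in absolute value. So Theorem 2 gives the order of magnitude that would result if each of them supplied one new prime.

One can also fix the index $k$ and ask whether any irregular pair $(p,k)$ exists. For $X=B$, the tables [9] suggest that one exists for every even $k\ge16$. The size of $B_k$ does not decide this, since its numerator could be made up of high powers of primes below $k$. We settle the question for almost all $k$.

**Theorem 3.** *Let $X\in\{B,E\}$. Uniformly for $z\ge1$ and large $K$, the number of even $k\le K$ for which the numerator of $X_k$ has no prime factor exceeding $zK$ is $O(zK/\log_2K)$. In particular:*

1. *All but $O(K/\log_2K)$ even $k\le K$ occur in an $X$-irregular pair.*
2. *If $\xi(k)\to0$, then for almost all even $k$ the numerator of $X_k$ has a prime factor exceeding $\xi(k)\,k\log_2k$.*

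Ribet [10] proved that if $(p,k)$ is a $B$-irregular pair, then the $\omega^{1-k}$-eigenspace of the $p$-class group of $\mathbb Q(\zeta_p)$ is nonzero. Here $\omega$ is the Teichmüller character. So for almost every even $k$, this eigenspace is nonzero for some $p\ge k+3$. This complements the recent result [2] that almost all primes have no small irregular index.

Our bounds remain far from Siegel's conjecture. They also give no control of residue classes, so for $X=H$ they do not separate the primes that split in $\mathbb Z[i]$ from the inert ones.

### The method

Our method bears some resemblance to an idea of Hu, Kim, Moree and Sha [4]. They study the Genocchi numbers $G_k=2(1-2^k)B_k$, which satisfy
$$
|G_{2n}|=4\,(2n)!\,\pi^{-2n}\,(1-2^{-2n})\,\zeta(2n).
$$
Passing from $B$ to $G$ thus removes one Euler factor of $\zeta$. Their lower bounds for Genocchi-irregular primes all come from this explicit factor and need no knowledge of the Bernoulli numerators.

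We also draw our information from the removal of Euler factors. However, multiplying by $1-\ell^k$ introduces primes that need not be irregular, so we cancel Euler factors against neighbouring Bernoulli numbers instead. For $r_n=|B_{2n}|/(2n)!$ we have
$$
\log r_n=(\text{linear in }n)+4^{-n}+9^{-n}+\tfrac12\,16^{-n}+25^{-n}+\cdots .
$$
In $r_{n+1}^4/r_n$ the term $4^{-n}$ cancels, and no new prime appears. We cancel in this way the terms coming from all prime powers up to nearly $\log N$. What remains decays so quickly in $n$ that it produces $\exp((2+o(1))N\log_2N)$ distinct products of $r_1,\dots,r_N$ with small exponents. Too few primes could not account for so many products.

The cancellation is the classical device of Richardson extrapolation. Counting distinct products by their exponent vectors is familiar from Erdős's work on sets with distinct subset products. We use neither the Kummer congruences nor linear forms in logarithms.

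## 2. Admissible sequences

For a positive rational $r$ put $h(r)=\sum_p|v_p(r)|\log p$.

**Definition.** A sequence $(r_n)_{n\ge1}$ of positive rationals is *admissible* if the following hold for some constant $C\ge1$.

**(A1)** $h(r_n)\le Cn\log(2n)$ for all $n$.

**(A2)** There are real numbers $\gamma,\delta$ such that, for all $n\geq 1$,
$$
\log r_n=\gamma+\delta n+u_n,\qquad u_n=\sum_{\alpha\in\mathcal Z}b_\alpha\alpha^{-n}.
$$
Here $\mathcal Z\subset\mathbb Z[i]$ is stable under complex conjugation and consists of numbers of modulus greater than $1$. For every $t\ge1$, it has at most $C\sqrt t$ elements of modulus at most $t$. The $b_\alpha$ are real, with $|b_\alpha|\le1$.

**(A3)** For every large $t$, the interval $[t/C,t]$ contains a *pivot*. A pivot is a rational integer $Q\ge4$ in $\mathcal Z$ such that $|b_Q|\ge1/Q$ and no other element of $\mathcal Z$ has modulus $Q$.

By (A2), each $u_n$ is real and $C_1:=\sum_{\alpha\in\mathcal Z}|\alpha|^{-1}$ is finite.

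**Lemma 1.** *Let $X\in\{B,E,H\}$ and $r_n=|X_{\kappa n}|/(\kappa n)!$.*

*(a) The sequence $(r_n)$ is admissible. For $X\in\{B,E\}$ the set $\mathcal Z$ consists of positive integers.*

*(b) Suppose that $p\ge\kappa N+3$ and $v_p(r_n)\ne0$ for some $n\le N$. Then $p$ is $X$-irregular, and $\log p\le\kappa N\log(\kappa N)+O(N)$.*

*Proof.* We first check (A2) and (A3) by taking logarithms of Euler products.

For $X=B$ we have $r_n=2(2\pi)^{-2n}\zeta(2n)$. The set $\mathcal Z$ consists of the numbers $\alpha=\ell^{2j}$ with $j\ge1$, and $b_\alpha=1/j$. Every $\ell^2$ is a pivot.

For $X=E$ we have $r_n=2(2/\pi)^{2n+1}L(2n+1,\chi)$, where $\chi$ is the nontrivial character modulo $4$. The set $\mathcal Z$ consists of the numbers $\alpha=\ell^{2j}$ with $\ell$ odd, and $b_\alpha=\chi(\ell)^j/(j\ell^j)$. Every $\ell^2$ with $\ell$ odd is a pivot.

For $X=H$, unique factorization in $\mathbb Z[i]$ gives
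$$
r_n=4(2\varpi)^{-4n}\prod_{(\lambda)}(1-\lambda^{-4n})^{-1},
$$
where $(\lambda)$ runs over the nonzero prime ideals. The product is positive, as one sees by pairing conjugate factors. The set $\mathcal Z$ consists of the distinct numbers $\alpha=\lambda^{4j}$, and $b_\alpha=1/j$. Since $|\alpha|$ is the square of the norm of $(\lambda)^j$, there are $O(\sqrt t)$ elements with $|\alpha|\le t$. If $\ell\equiv3\pmod4$, the only ideal of norm $\ell^2$ is $(\ell)$, so $\ell^4$ is a pivot.

In each case (A3) holds because $[y/2,y]$ contains a prime $\ell\equiv3\pmod 4$ for all large $y$.

Now let $k=\kappa n$. The denominator of $X_k$ is squarefree and has no prime factor exceeding $k+1$. For $B$ this follows from the von Staudt–Clausen theorem, and for $H$ from its analogue proved by Hurwitz [5]. The $E_k$ are integers. The denominator is therefore at most $4^{k+1}$. Since $r_n=e^{O(n)}$, the numerator of $X_k$ has absolute value at most $\exp(k\log k+O(k))$. This gives (A1).

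A prime $p$ as in (b) divides neither $k!$ nor the denominator of $X_k$. It therefore divides the numerator, and $k\le p-3$. Both assertions of (b) follow. ∎

In Sections 3–5 we fix an admissible sequence. Implied constants may depend on it, and $N$ is a large integer.

For $A\subset[N]:=\{1,\dots,N\}$, let $\rho(A)$ be the rank of the multiplicative group generated by the $r_n$ with $n\in A$. For $J\ge1$ put
$$
U(A,J)=\#\Big\{\sum_{n\in A}a_nu_n:\ a_n\in\mathbb Z,\ |a_n|\le J\Big\}.
$$
We will compare an upper and a lower bound for $U(A,J)$.

## 3. The upper bound

Put $R_p=\sum_{n\le N}|v_p(r_n)|$. By (A1),
$$
\sum_pR_p\log p\le W:=CN^2\log(2N).\tag{2}
$$

**Lemma 2.** *For $A\subset[N]$ and $J\ge1$,*
$$
\log U(A,J)\le\log(9J^2N^3)+\sum_p\log(1+2JR_p).\tag{3}
$$
*If $J=N^{o(1)}$, then, uniformly in $A$,*
$$
\log U(A,J)\le(1+o(1))\,\rho(A)\log N+O(N/\log N).\tag{4}
$$

*Proof.* The matrix $(v_p(r_n))$, with rows indexed by primes and columns by $n\in A$, has rank $\rho=\rho(A)$. Choose a set $S$ of $\rho$ primes whose rows span its row space. The positive rational $\prod r_n^{a_n}$ is then determined by its valuations at the primes in $S$. If all $|a_n|\le J$, its valuation at $p$ is an integer of absolute value at most $JR_p$. Moreover,
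$$
\sum a_nu_n=\log\prod r_n^{a_n}-\gamma\sum a_n-\delta\sum na_n .
$$
The integers $\sum a_n$ and $\sum na_n$ take at most $3JN$ and $3JN^2$ values respectively. Hence
$$
U(A,J)\le9J^2N^3\prod_{p\in S}(1+2JR_p),
$$
which implies (3).

For (4) we may assume $\rho\ge1$. By (2) we have $2\sum_pR_p\le3W$, so concavity of the logarithm gives
$$
\sum_{p\in S}\log(1+2JR_p)\le\rho\log(1+3JW/\rho).
$$
The right side increases with $\rho$, so we may replace $\rho$ by $\rho'=\rho+N/(\log N)^2$. Since $1+3JW/\rho'\le N^{1+o(1)}$, we obtain (4). ∎

## 4. The lower bound: cancelling Euler factors

For $F(t)=\sum_jf_jt^j\in\mathbb Z[t]$ put
$$
\|F\|=\sum_j|f_j|,\qquad y(F,n)=\sum_jf_ju_{n+j}.
$$
Let $Q$ be a pivot. Call $F$ a *$Q$-filter* if $F(1/Q)\ne0$ and $F(1/\alpha)=0$ for all $\alpha\in\mathcal Z$ with $|\alpha|<Q$. If a $Q$-filter has degree at most $D$, then $Q^DF(1/Q)$ is a nonzero integer, so
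$$
Q^{-D}\le|F(1/Q)|\le\|F\|.\tag{5}
$$

**Lemma 3.** *The following holds for all large $N$. Let $Q\le(\log N)^2$ be a pivot, and let $F$ be a $Q$-filter of degree at most $D$ with $\|F\|Q^D\le N$. Then for every $n\ge\sqrt N$,*
$$
y(F,n)=b_QF(1/Q)\,Q^{-n}(1+\varepsilon)\qquad\text{for some }|\varepsilon|\le\tfrac13 .
$$

*Proof.* By (A2),
$$
y(F,n)=\sum_{\alpha\in\mathcal Z}b_\alpha F(1/\alpha)\,\alpha^{-n}.
$$
The terms with $|\alpha|<Q$ vanish. The only term with $|\alpha|=Q$ is the stated main term. By (5) and (A3), its modulus is at least $Q^{-n-D-1}$.

Every remaining $\alpha$ satisfies $|\alpha|^2\ge Q^2+1$, because $|\alpha|^2$ is an integer. These terms therefore contribute at most
$$
\|F\|\sum_{|\alpha|>Q}|\alpha|^{-n}\le C_1\|F\|\,(Q^2+1)^{-(n-1)/2}.
$$
Using $\log(1+Q^{-2})\ge1/(2Q^2)$, we get
$$
|\varepsilon|\le C_1\|F\|Q^{D+2}(1+Q^{-2})^{-(n-1)/2}
\le C_1N(\log N)^4\exp\Big(-\frac{\sqrt N-1}{4(\log N)^4}\Big).
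$$
The right side tends to $0$. ∎

**Lemma 4.** *Let $M\ge2$ be an integer, and let $y_1,\dots,y_m$ be nonzero reals with $|y_{i+1}|\le|y_i|/M$. Then the $M^m$ sums $\sum d_iy_i$ with $d_i\in\{0,\dots,M-1\}$ are distinct.*

*Proof.* Suppose that two choices of digits first differ at the index $i$. This index contributes at least $|y_i|$ in modulus to the difference of the sums. The later indices contribute at most $(M-1)|y_i|\sum_{j=1}^{m-i}M^{-j}<|y_i|$. ∎

**Lemma 5.** *For a pivot $Q$ put $J_Q=Q(2Q)^{C\sqrt Q}$. If $N$ is large and $Q\le(\log N)^2/(\log_2N)^4$, then $\log J_Q=O(\log N/\log_2N)$ and*
$$
\log U([N],J_Q)\ge(N-2\sqrt N)\log\lfloor Q/2\rfloor .
$$

*Proof.* Let
$$
F(t)=\prod_{\alpha\in\mathcal Z,\ |\alpha|<Q}(\alpha t-1).
$$
Its coefficients lie in $\mathbb Z[i]$ and are fixed by conjugation, so they are integers. Thus $F$ is a $Q$-filter. Its degree $D$ is at most $C\sqrt Q$, and $\|F\|\le(2Q)^D$.

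The hypothesis on $Q$ gives $\sqrt Q\log(2Q)=O(\log N/\log_2N)$. This proves the estimate for $J_Q$. It also shows that $\|F\|Q^D\le N$ and $D\le\sqrt N$ for large $N$.

Consider the numbers $y(F,n)$ with $\sqrt N\le n\le N-D$. There are at least $N-2\sqrt N$ of them. By Lemma 3 they are nonzero and satisfy
$$
|y(F,n+1)|\le\frac2Q\,|y(F,n)|.
$$
Put $M=\lfloor Q/2\rfloor$. By Lemma 4, the sums $\sum_nd_n\,y(F,n)$ with integers $0\le d_n<M$ are distinct. Each is an integer combination of $u_1,\dots,u_N$ whose coefficients have absolute value at most $M\|F\|\le J_Q$. ∎

**Proposition 6.** *Every admissible sequence satisfies*
$$
\rho([N])\ge(2+o(1))\frac{N\log_2N}{\log N}.
$$

*Proof.* Put $t=(\log N)^2/(\log_2N)^4$ and choose a pivot $Q\in[t/C,t]$. Then $\log\lfloor Q/2\rfloor=(2+o(1))\log_2N$ and $J_Q=N^{o(1)}$. Lemma 5 and (4) give
$$
(2+o(1))N\log_2N\le(1+o(1))\,\rho([N])\log N+O(N/\log N),
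$$
and the claim follows. ∎

The factor $\log_2N$ is essential below. It makes the rank exceed the number of primes up to any fixed multiple of $N$.

## 5. Sparse sets of indices

For Theorem 3 we need filters supported on a prescribed set.

**Proposition 7.** *Suppose that $\mathcal Z$ consists of positive integers. If $N$ is large and $A\subset[N]$ satisfies $|A|\ge N/\log_2N$, then*
$$
\rho(A)\ge\frac{|A|\log_2N}{6\log N}.
$$

*Proof.* Choose a pivot $Q$ with $(\log N)^{1/5}/C\le Q\le(\log N)^{1/5}$. Let $\alpha_1,\dots,\alpha_s$ be the elements of $\mathcal Z$ below $Q$. Then $s+1\le Q$ and $s=O((\log N)^{1/10})$. Put
$$
D=\lceil(\log N)^{1/5}\rceil,\qquad L=\lceil(\log N)^{1/2}\rceil,\qquad Y=Q^{(s+1)(D+1)}.
$$
Since $(s+1)(D+1)=O((\log N)^{3/10})$, we have
$$
\log Y=o(L\log Q),\qquad Q^L=N^{o(1)}.\tag{6}
$$

*Step 1: choosing starting points.* Call $n\in A$ *good* if $n\ge\sqrt N$ and $[n,n+D]$ contains at least $s+1$ elements of $A$. In any block of $D$ consecutive integers, only the last $s$ elements of $A$ can fail the second condition. The number of elements of $A$ that are not good is therefore at most
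$$
\sqrt N+s(N/D+1)=O\big(N(\log N)^{-1/10}\big)=o(|A|).
$$
Choosing greedily, we find good elements $n_1<\dots<n_m$ with $n_{i+1}-n_i\ge L$ and $m\ge(1+o(1))|A|/L$.

*Step 2: constructing filters.* For a good $n$, choose integers $0=e_0<e_1<\dots<e_s\le D$ with every $n+e_j\in A$. Define
$$
F_n(t)=\det\begin{pmatrix}
t^{e_0}&\cdots&t^{e_s}\\
\alpha_1^{D-e_0}&\cdots&\alpha_1^{D-e_s}\\
\vdots&&\vdots\\
\alpha_s^{D-e_0}&\cdots&\alpha_s^{D-e_s}
\end{pmatrix}\in\mathbb Z[t].
$$
At $t=1/\alpha_i$ two rows are proportional, so $F_n(1/\alpha_i)=0$.

Suppose that $F_n(1/Q)=0$. A linear relation among the columns then gives a nonzero real polynomial $\sum_{j=0}^sc_jt^{e_j}$ vanishing at the $s+1$ distinct positive numbers $1/Q,1/\alpha_1,\dots,1/\alpha_s$. This contradicts Descartes' rule of signs. Hence $F_n$ is a $Q$-filter.

Expanding the determinant gives $\|F_n\|\le(s+1)!\,Q^{sD}$, so $\|F_n\|Q^D\le Y\le N$. By construction, $y(F_n,n)$ involves only $u_k$ with $k\in A\cap[n,n+D]$.

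*Step 3: counting.* Put $y_i=y(F_{n_i},n_i)$. By Lemma 3 and (5), these numbers are nonzero and
$$
|y_{i+1}|\le2YQ^{-L}|y_i|.
$$
Let $M=\lfloor Q^L/(2Y)\rfloor$. By (6), $\log M=(1+o(1))L\log Q$. Lemma 4 gives $M^m$ distinct sums $\sum d_iy_i$.

The intervals $[n_i,n_i+D]$ are disjoint. So each of these sums is an integer combination of the $u_k$ with $k\in A$, with coefficients of absolute value at most $MY\le Q^L$. Therefore
$$
\log U(A,Q^L)\ge m\log M\ge(1+o(1))|A|\log Q=\big(\tfrac15+o(1)\big)|A|\log_2N.
$$
Now apply (4) with $J=Q^L$. Its error term is negligible because $|A|\log_2N\ge N$. ∎

## 6. Proofs of the theorems

Let $r_n=|X_{\kappa n}|/(\kappa n)!$, as in Lemma 1.

### Proof of Theorem 1

Take $N=\lfloor\log x/(\kappa\log_2x)\rfloor$. At least $\rho([N])$ primes occur in the factorizations of $r_1,\dots,r_N$. Only $O(N/\log N)$ of them are less than $\kappa N+3$. By Proposition 6, the number of the others is at least
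$$
(2+o(1))\frac{N\log_2N}{\log N}=\Big(\frac2\kappa+o(1)\Big)\frac{\log x\,\log_3x}{(\log_2x)^2}.
$$
By Lemma 1(b), each of these primes is $X$-irregular and satisfies
$$
\log p\le\frac{\log x}{\log_2x}\big(\log_2x-\log_3x+O(1)\big)\le\log x
$$
when $x$ is large. ∎

### Proof of Theorem 2

Put
$$
\Phi(x)=\int_2^x\frac{I_X(t)}{t\log t}\,dt=\sum_{\substack{p\le x\\ p\ X\text{-irregular}}}\log\frac{\log x}{\log p}.
$$
Fix a pivot $Q$ with $\log\lfloor Q/2\rfloor\ge2\kappa+3$. Then $J=J_Q$ is a constant. Take
$$
N=\Big\lfloor\frac{\log x}{2JC\log_2x}\Big\rfloor.
$$
Lemma 5 and (3) give
$$
(2\kappa+3+o(1))N\le\sum_p\log(1+2JR_p).\tag{7}
$$

There are $(\kappa+o(1))N/\log N$ primes less than $\kappa N+3$. By (2), each contributes at most $(2+o(1))\log N$ to this sum. Together they contribute at most $(2\kappa+o(1))N$.

Every other prime with $R_p>0$ is $X$-irregular, by Lemma 1(b). For $a\ge0$ and $\tau>0$ we have $1+a\le\max(1,\tau)(1+a/\tau)$, and hence
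$$
\log(1+a)\le\max(0,\log\tau)+a/\tau .
$$
Apply this with $a=2JR_p$ and $\tau=\log x/\log p$. By (2) and the choice of $N$, these primes contribute at most
$$
\Phi(x)+\frac{2J}{\log x}\sum_pR_p\log p
\ \le\ \Phi(x)+\frac{2JCN^2\log(2N)}{\log x}
\ \le\ \Phi(x)+N.
$$
Thus (7) yields $\Phi(x)\ge(2+o(1))N$. This proves the first assertion.

Suppose that $I_X(t)\le c'\log t/\log_2t$ for all large $t$. Integrating gives $\Phi(x)\le(c'+o(1))\log x/\log_2x$, so $c'\ge c$. This proves the assertion about the limit superior.

Finally, $\int_v^\infty T^{-2}\log(T/v)\,dT=1/v$ for $v>0$. Therefore
$$
\sum_{p\ X\text{-irregular}}\frac1{\log p}=\int_{\log2}^\infty\frac{\Phi(e^T)}{T^2}\,dT.
$$
The integrand is at least $c/(T\log T)$ for large $T$, so the integral diverges. ∎

### Proof of Theorem 3

Let $N=\lfloor K/2\rfloor$. Let $A$ be the set of $n\le N$ for which the numerator of $X_{2n}$ has no prime factor exceeding $zK$. For $n\in A$, the factorization of $r_n$ involves only primes up to $zK+1$. Hence $\rho(A)=O(zK/\log K)$.

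If $|A|\ge N/\log_2N$, then Proposition 7 gives $|A|=O(zK/\log_2K)$. Otherwise the same bound holds trivially, since $z\ge1$. This proves the main assertion.

For the first consequence, take $z=2$. A prime $p>2K$ satisfies $p\ge k+3$ for every $k\le K$.

For the second, fix $\eta>0$. When $K$ is large, every $k\in(\sqrt K,K]$ satisfies $\xi(k)\,k\log_2k\le\eta K\log_2K$. Taking $z=\eta\log_2K$ shows that the exceptional $k$ have upper density $O(\eta)$. Since $\eta$ is arbitrary, they have density zero. ∎
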